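\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conv}[theorem]{Convention}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\nm}[1]{\lVert#1\rVert}
\newcommand{\gen}[1]{\langle#1\rangle}
\setlist[enumerate,1]{label={\upshape(\arabic*)}}

\begin{document}
\title{Resolution of arc-symmetric subanalytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
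The known global smoothings of subanalytic sets have even degree. We determine which compact subanalytic sets of pure dimension have a resolution of singularities, that is, a generically one-to-one smoothing. They are exactly the generically arc-symmetric sets. As a consequence, a subanalytic arc-analytic function on a compact manifold of any dimension becomes analytic after a single proper, generically one-to-one analytic map. The proof rests on a local uniformization theorem whose coordinates are rational functions of the jets of the set.
\end{abstract}
\maketitle

\section*{Introduction}
Arc-symmetric sets and arc-analytic functions were introduced by Kurdyka \cite{Kur}. In the semialgebraic category both are governed by Hironaka's theorem. Arc-symmetric sets can be desingularized \cite{Kur}, and arc-analytic functions become analytic after global blowings-up \cite{BM}. A subanalytic set, however, need not lie in an analytic set of the same dimension, and much less is known in that category, cf.\ \cite{Ada}. Bierstone and Milman \cite{BM} and Parusi\'nski \cite{Par} proved that a subanalytic arc-analytic function becomes analytic after \emph{local} blowings-up. The problem of passing from these local maps to a global one goes back to the origins of the subject, cf.\ \cite{KPa}, and is recorded as open in \cite{KP}. For sets, the strongest global result is the smoothing theorem of Bierstone and Parusi\'nski \cite{BP}. Savi \cite{Sav} showed that its maps are even-to-one, and found topological obstructions to smoothings of odd degree. The examples in \cite{BB, BP} and \cite[Example 1.6]{KP} show that global blowings-up of the target, or of a coherent ideal, are inadequate tools here.

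In this paper we decide when a one-to-one smoothing exists. The main result is Theorem \ref{main}: a compact subanalytic set of pure dimension has a resolution of singularities if and only if it is generically arc-symmetric. In Theorem \ref{functions} we deduce that the local blowings-up of \cite{BM, Par} can be replaced by one proper analytic map which is an isomorphism between dense open sets. This map is itself dominated by local blowings-up, and so the result characterizes subanalytic arc-analytic functions. We do not claim that the map is a composite of blowings-up, or that its complexification is generically injective, as Kuo's notion of real modification requires \cite{Kuo, KoP}. These narrower forms of the problem for functions are not decided here.

Local uniformizations usually fail to glue because their centers do not extend. We therefore use only coordinates that are globally defined from the start, namely rational functions of the jets of the set. They are introduced in Section 1, and are related to the higher Nash blowings-up of \cite{Yas}. In Sections 2 and 3 we study Taylor series over non-archimedean fields, using discs and annuli in the spirit of \cite{BN}. In Sections 4 and 5 we prove that jets provide enough coordinates. The overall plan, local uniformization followed by compactness, is Zariski's \cite{Zar}, as is the reduction to valuations of rank one, cf.\ also \cite{NS}. The charts are glued in Section 6, and Section 7 deals with functions.

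Throughout, \emph{definable} refers to the o-minimal structure $\R_{\mathrm{an}}$ of globally subanalytic sets, and $\R\{s\}$ is the ring of convergent power series in a tuple $s$.

\section{Arc-symmetry and jet functions}

We fix a compact subanalytic set $X\subset\R^N$ of pure dimension $n\geq1$.

\begin{definition}
A \emph{resolution} of $X$ is an analytic map $\sigma$ from a compact analytic $n$-manifold $X'$ onto $X$ with the following property. For some closed subanalytic set $Z\subset X$ with $\dim Z<n$, the set $X\setminus Z$ is an analytic manifold, $\sigma^{-1}(Z)$ is nowhere dense, and $\sigma$ maps $X'\setminus\sigma^{-1}(Z)$ isomorphically onto $X\setminus Z$.
\end{definition}

Recall that a set $Y\subset\R^N$ is \emph{arc-symmetric} if it contains every analytic arc $\gamma\colon(-1,1)\to\R^N$ with $\gamma((-1,0))\subset Y$.

\begin{definition}
The set $X$ is \emph{generically arc-symmetric} if there is a closed subanalytic set $Z$ with $\dim Z<n$ such that every analytic arc $\gamma$ with $\gamma((-1,0))\subset X\setminus Z$ satisfies $\gamma((0,\varepsilon))\subset X$ for some $\varepsilon>0$.

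The set $X$ has the \emph{continuation property} if $\psi(W)\subset X$ whenever $W$ is a connected analytic $n$-manifold, $\psi\colon W\to\R^N$ is analytic of generic rank $n$, and $\psi^{-1}(X)$ has nonempty interior.
\end{definition}

\begin{prop}\label{easy}
If $X$ has a resolution, then it is generically arc-symmetric. If $X$ is generically arc-symmetric, then it has the continuation property.
\end{prop}
\begin{proof}
Let $\sigma$ be a resolution and let $\gamma((-1,0))\subset X\setminus Z$. By Puiseux's theorem, $\gamma(-\tau^m)=\sigma(\gamma'(\tau))$ for an analytic germ $\gamma'$ and some $m\geq1$, which we take minimal. If $m$ were even, injectivity over $X\setminus Z$ would give $\gamma'(\tau)=\gamma'(-\tau)$, contradicting minimality. Thus $m$ is odd, and $\gamma(\tau)\in X$ for small $\tau>0$.

Now suppose that $X$ is generically arc-symmetric and that $\psi$ violates the continuation property. Stratify $W$ compatibly with the closed set $\psi^{-1}(X)$ and the nowhere dense set $\psi^{-1}(Z)$. Since $W$ is connected, an open stratum inside $\psi^{-1}(X)$ and an open stratum outside it meet along a stratum of codimension one. The image of a transversal segment gives a contradiction.
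\end{proof}

\begin{conv}
From now on, except in the statement of Theorem \ref{main}, $X$ is assumed to have the continuation property.
\end{conv}

After a linear change of coordinates, the projection $z=(x_1,\ldots,x_n)$ has finite fibers on $X$. Let $X^0$ be the set of points near which $X$ is the graph of an analytic map of $z$. It is open in $X$, and $\dim(X\setminus X^0)<n$. The derivatives $\partial^\alpha x_j/\partial z^\alpha$ are definable analytic functions on $X^0$.

\begin{definition}
A \emph{jet function} is a quotient $P/Q$ of two real polynomials in the functions $\partial^\alpha x_j/\partial z^\alpha$. We regard it as a map $X^0\to\PP^1(\R)$, equal to $\infty$ where $Q=0$. For an $n$-tuple $g$ of jet functions, let $\Gamma_g\subset\R^n\times X$ be the closure of
$$\{(g(x),x):x\in X^0,\ g(x)\in\R^n\}.$$
A \emph{section} (of $g$) is an analytic map on a connected open subset of $\R^n$, or a germ of such a map, whose graph lies in $\Gamma_g$.
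\end{definition}

Let $\psi\colon W\to X$ be analytic of generic rank $n$, where $W$ is a connected $n$-manifold. By the chain rule, for every jet function $h$ the composite $h\circ\psi$ agrees generically with a meromorphic function on $W$ or with the constant $\infty$. These meromorphic functions form a field $K(\psi)$. A section $\varphi$ of $g$ satisfies $g\circ\varphi=\mathrm{id}$ generically, and so has generic rank $n$.

\begin{lemma}\label{perm}
Let $W$ be a connected $n$-manifold and $(\ell,\psi)\colon W\to\R^n\times\R^N$ an analytic map, with $\ell$ of generic rank $n$. If it sends a nonempty open set into $\Gamma_g$, then it sends $W$ into $\Gamma_g$.
\end{lemma}
\begin{proof}
On some open set we have $g\circ\psi=\ell$. Hence $\psi$ has generic rank $n$, and $\psi(W)\subset X$. The meromorphic identity $g\circ\psi=\ell$ then holds on all of $W$.
\end{proof}

\begin{lemma}\label{sections}
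Let $\varphi$ be a section of $g$ near $b$, and let $w$ denote the coordinates of $\R^n$.
\begin{enumerate}
\item The field $K(\varphi)$ contains the $w_i$ and the components of $\varphi$, and is stable under each $\partial/\partial w_i$.
\item If $h\in K(\varphi)^n$ is analytic at $b$, with nonzero Jacobian there, then $\varphi\circ h^{-1}$ is a section near $h(b)$.
\item Outside a definable set $\Sigma_g\subset\R^n$ of dimension less than $n$, the set $\Gamma_g$ is locally a finite disjoint union of continuous graphs. The number of germs of sections of $g$ at a point is bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
The field $K(\varphi)$ is stable under each $\partial/\partial z_j$ and contains $w=g\circ\varphi$. Inverting the matrix $\partial w/\partial z$ gives (1). Condition (2) is clear. Condition (3) follows from cell decomposition, since $\dim\Gamma_g\leq n$ and finitely many distinct germs have distinct values at a generic nearby point.
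\end{proof}

We call the passage from $(\varphi,b)$ to $(\varphi\circ h^{-1},h(b))$ a \emph{change of jet coordinates}.

\section{Valued models and tame germs}

Let $L$ be an elementary extension of $\R_{\mathrm{an}}$, and let $L\gen{a}$ denote the extension generated by a tuple $a$. Analyticity at a point is a definable condition in definable families \cite{DM}. Hence it makes sense for $L$-definable maps, and the identity theorem and Lemmas \ref{perm} and \ref{sections} hold over $L$. Sections over $L$ are always $L$-definable, whereas jet functions keep real coefficients.

A tuple is \emph{generic} over $L$ if it lies in no $L$-definable set with empty interior. An element is \emph{infinitesimal} if its modulus is less than every positive real number. Convergent series can be evaluated at infinitesimals. We often write an element bounded by a real number as a real number plus an infinitesimal, and expand a series again accordingly.

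We use the preparation theorem \cite{Par2, LR} in the following form.

\begin{theorem}\label{prep}
Given finitely many definable functions of $(y,\zeta)\in\R^m\times\R$, there is a cell decomposition such that, on each cell open in the direction of $\zeta$, each function equals
$$c(y)\,u^q\,U\bigl(\kappa(y),\rho_-(y)/u,\,u/\rho_+(y)\bigr),\qquad u=|\zeta-\theta(y)|^{1/d}>0.$$
Here $q\in\Z$, the functions $c,\kappa,\rho_\pm,\theta$ are definable, and the argument of $U$ stays in a compact set near which $U$ is analytic and nonvanishing. Only $c,q,U$ depend on the function. Either of the last two arguments may be absent. \qed
\end{theorem}

A \emph{valued model} is a pair $(L,V)$, where $V$ is a proper convex subring of $L$ with archimedean value group. We write $\m$ for its maximal ideal and $\nm{\cdot}\colon L\to\R_{\geq0}$ for an associated absolute value. Nonzero real numbers have norm $1$, elements of $\m$ are infinitesimal, and the value group is divisible. Since $\R_{\mathrm{an}}$ is polynomially bounded, the following facts hold for any proper convex subring $V$, by \cite{DL}.
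\begin{enumerate}[label=(V\arabic*)]
\item A maximal elementary substructure $k$ of $L$ contained in $V$ maps bijectively onto $V/\m$.
\item If $L\prec L'$ and $V'$ is a convex subring of $L'$ with $V'\cap L=V$, then $(L,V)\prec(L',V')$.
\end{enumerate}

\begin{definition}
A germ $h$ at $0\in L^m$ is \emph{tame} if
$$h(s)=c\,\Phi(p,s/\delta),$$
where $c\in L$, $\delta$ is a positive unit of $V$, $p$ is a tuple of infinitesimals, and $\Phi$ is a real convergent series. A map is tame if its components are. We write $\nm{h}$ for the supremum of the norms of the Taylor coefficients $h_\alpha$.
\end{definition}

By \cite[Lemma 4.12]{DD}, each $\Phi=\sum\Phi_\alpha(p)s^\alpha\in\R\{p,s\}$ can be written as
\begin{equation}\label{split}
\Phi=\sum_{\alpha\in A}\Phi_\alpha(p)s^\alpha U_\alpha(p,s),\qquad A\text{ finite},\quad U_\alpha\text{ units}.
\end{equation}
In particular, a tame germ with zero Taylor series vanishes. We may therefore delete from $\Phi$ any set of terms whose coefficients vanish at the given $p$.

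\begin{lemma}\label{tame}
Let $h$ be a tame germ.
\begin{enumerate}
\item For each $\varepsilon>0$, the norms $\nm{h_\alpha}$ take only finitely many values greater than $\varepsilon$. One can choose $c$ with $\nm{c}=\nm{h}$.
\item The germ extends analytically to a definable box containing $\m^m$. On $\m^m$ it is the sum of its Taylor series, and its germ at each point of $\m^m$ is tame of norm at most $\nm{h}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Evaluation at $p$ gives a multiplicative seminorm on $\R\{p\}$, bounded by $1$. The series of norm less than $1$ form a prime ideal $\mathfrak q$. It is finitely generated, so its elements have norm at most some $\gamma<1$. In $\R\{p\}_{\mathfrak q}$, the ideals $\{\nm{\cdot}\leq\varepsilon\}$ with $\varepsilon\geq\gamma^j$ contain the $j$th power of the maximal ideal. Hence they form a finite chain, which proves the first assertion. For the second one, factor out of \eqref{split} the largest of the $|\Phi_\alpha(p)|$, $\alpha\in A$.

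Condition (2) follows from Taylor's formula, since $s/\delta$ is infinitesimal for $s\in\m^m$.
\end{proof}

Let $\xi_1$ be greater than all elements of $\m$ and smaller than all positive units of $V$. Let $V_1$ be the ring of those $x\in L\gen{\xi_1}$ for which $|x|$ is less than every positive element of $L\setminus V$. Then $V_1\cap L=V$, and $\nm{\xi_1-\theta}=\max(1,\nm{\theta})$ for $\theta\in L$. By Theorem \ref{prep}, the value group is unchanged. Iterating, we obtain a valued model $(L\gen{\xi},V')$ with $\xi=(\xi_1,\ldots,\xi_m)$ generic over $L$. We call $\xi$ a \emph{Gauss tuple}.

\begin{lemma}\label{gauss}
Let $\xi$ be a Gauss tuple.
\begin{enumerate}
\item For every $L$-definable function $e$, we have $e(\xi+\eta)=e(\xi)U(p,\eta/\delta)$ near $\eta=0$, where $U(p,\eta/\delta)$ is tame over $L\gen{\xi}$ and $U(p,0)=1$.
\item If $h$ is tame over $L$, then $\nm{h(\xi)}=\nm{h}$.
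\end{enumerate}
\end{lemma}
\begin{proof}
To prove (1), we use induction on $m$ and apply Theorem \ref{prep} in the last variable. The assertion holds for $c,\kappa,\rho_\pm,\theta$. The values at $\xi$ of $1/(\zeta-\theta)$ and $\theta/(\zeta-\theta)$ lie in $V'$. So the assertion also holds for $u$, once $\delta$ is divided by a suitable unit. It remains to substitute.

To prove (2), evaluate \eqref{split} at $\xi/\delta$, which is infinitesimal. A nontrivial Laurent monomial in $\xi$, multiplied by a unit of $V$, is infinitesimal or has infinitesimal inverse. Hence one of the terms $h_\alpha\xi^\alpha$ of maximal norm dominates all the other terms.
\end{proof}

\section{Continuation along a line}

We work in a valued model $(L,V)$.

\begin{lemma}\label{normal}
Given finitely many definable functions on $[0,\omega)$, where $\omega\leq\infty$, one can divide this interval into finitely many points and open intervals $J$ such that, on $J$, each function has the form
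\begin{equation}\label{form}
F(\zeta)=c\,u^q\,\Phi(p,\rho_-/u,\,u/\rho_+),\qquad \zeta=\theta\pm u^d,\quad 0\leq\rho_-<u<\rho_+,\quad|\theta|\leq2\zeta.
\end{equation}
Here $p$ is infinitesimal, $\Phi$ converges when its last two variables have modulus less than $2$, and $\rho_+=\infty$ only if $J$ is unbounded.
\end{lemma}
\begin{proof}
Apply Theorem \ref{prep}. Consider the part of an interval where $|\theta|\leq2\zeta$ and both $\rho_-/u$ and $u/\rho_+$ are less than a small real number. There we get \eqref{form} after multiplying $\rho_\pm$ by real constants.

The rest consists of finitely many pieces, on each of which $u$ varies by a bounded real factor. By compactness, they can be cut into finitely many intervals on which the functions are convergent series in a multiple of $\zeta-\theta'$, where $\theta'$ is the left endpoint. This is \eqref{form} with $\rho_-=0$, $d=1$ and $q=0$.
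\end{proof}

The product of the last two arguments in \eqref{form} is constant. Collecting terms therefore gives a formal Laurent expansion $\sum_{i\in\Z}a_iu^i$ with $a_i\in L$.

\begin{lemma}\label{laurent}
Let $u_0$ be a value of $u$ on $J$, and put $H(w)=F(\theta\pm u_0^dw^d)$. Then
$$\sup_{j\geq0}\nm{H^{(j)}(1)}=\sup_{i\in\Z}\nm{a_iu_0^i}.$$
The same holds with $F$ replaced by $F-P$, for any $P\in L[\zeta]$.
\end{lemma}
\begin{proof}
In both cases $H(w)=c'\Phi'(p',w)$, where $p'$ is infinitesimal and $\Phi'$ is holomorphic near $\{0\}\times\{|w|=1\}$. The Laurent coefficients of $\Phi'$ in $w$ and its $w$-derivatives at $w=1$ generate the same ideal of $\R\{p'\}$. Indeed, by the identity theorem they do so modulo each power of the maximal ideal, and Krull's theorem applies. It remains to evaluate at $p'$.
\end{proof}

Suppose that $a_i=0$ for all $i\notin d\N$. By Lemma \ref{laurent}, the corresponding terms can be deleted. So $F$ is a polynomial on $J$ if $\rho_+=\infty$, and otherwise
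\begin{equation}\label{disc}
F(\zeta)=c'\Psi\bigl(p',(\zeta-\theta)/\rho_+^d\bigr),
\end{equation}
where $p'$ is infinitesimal and $\Psi$ converges when its last variable has modulus less than $2$.

This applies to an analytic germ at $0$. On the first interval we have $\theta=\rho_-=0$, and Taylor's formula excludes the exponents outside $d\N$. Thus \emph{a definable analytic function of one variable is the sum of its Taylor series near each point}.

The next result is the key step. It fails for general definable germs.

\begin{prop}\label{line}
Let $F$ be a definable analytic germ at $0$ with values in $L^N$ and Taylor coefficients $F_j$. Assume that some definable set $Y\subset L\times L^N$ with finite fibers over $L$ contains, up to finitely many points, the graph of every definable analytic continuation of $F$ to an interval. Then either $F$ is a polynomial, or there is $r>0$ such that $F(rs)$ is tame and $\nm{F_jr^j}$ does not tend to $0$.
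\end{prop}
\begin{proof}
Subdivide $L$ so that $Y$ is a finite union of analytic graphs over each open interval. A continuation that enters such an interval follows one of the graphs. Hence $F$ has a continuation to some $[0,\omega)$ which cannot be continued further. We apply Lemma \ref{normal} to its components.

Let $D$ be the set of $\zeta\geq0$ with $\nm{F_j\zeta^j}\to0$. It is a nontrivial initial segment, closed under addition. The series $G=\sum F_j\zeta^j$ converges on $\pm D$, in the completion of $L$. Let $S$ be the set of points of $D\cap[0,\omega)$ at which $F$ and $G$ have the same derivatives of all orders. Then $0\in S$. Both functions are locally sums of their Taylor series, so $S$ is open and closed in $D\cap[0,\omega)$.

Let $J$ be one of the intervals, and let $\zeta_0=\theta\pm u_0^d\in J\cap D$. Then $\nm{\theta}$ and $\nm{u_0^d}$ are at most $\nm{\zeta_0}$. We can therefore expand $G(\theta\pm u^d)=\sum G_iu^i$, where $G_i$ does not depend on $\zeta_0$ and vanishes for $i\notin d\N$. Let $P_m$ be the partial sums of $G$. As a series in $w=u/u_0$, the difference $G-P_m$ has coefficients, and derivatives at $w=1$, of norm at most $\sup_{j>m}\nm{F_j\zeta_0^j}$. Applying Lemma \ref{laurent} to $F-P_m$ and letting $m\to\infty$, we see that
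$$\zeta_0\in S\quad\text{if and only if}\quad a_i=G_i\text{ for all }i.$$
Thus, if $J$ meets $S$, then $J\cap D\subset S$ and $a_i=0$ for $i\notin d\N$. If $J$ is also bounded, then \eqref{disc} continues $F$ past $\sup J$, so that $\sup J<\omega$. If moreover $\sup J\in D$, then the next interval meets $S$.

Starting from $0$, we reach an interval $J$ which meets $S$ and has $\sup J\notin D$. If $J$ is unbounded, then $G$, and hence $F$, is a polynomial. Otherwise put $r=\rho_+^d$. Since $|\theta|\in D$ and $\sup J\leq|\theta|+r$, we have $r\notin D$. That is, $\nm{F_jr^j}$ does not tend to $0$. It follows that $\theta/r\in\m$, so the right side of \eqref{disc} is a tame function of $s=\zeta/r$ at $s=0$. It has the same derivatives as $G$ at a point of $J\cap D$, and this point lies in $r\m$. By Lemma \ref{tame}(2), its Taylor series at $0$ is $G$. Hence it equals $F$ near $0$.
\end{proof}

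\begin{lemma}\label{generic}
Let $\ell\colon L^{n-1}\times L\to L^n$ be a polynomial map of generic rank $n$, and let $\xi$ be a Gauss tuple of length $n-1$. Let $\varphi$ be a section over $L$ whose domain contains $\ell(\xi,0)$. Then $F(\zeta)=\varphi(\ell(\xi,\zeta))$ satisfies the assumption of Proposition \ref{line} over $L\gen{\xi}$.
\end{lemma}
\begin{proof}
A continuation of $F$ to an interval $I$ is the member $\tilde F(\xi,\cdot)$ of an $L$-definable family $\tilde F(\eta,\zeta)$ of continuations, with $\eta$ near $\xi$.

We claim that $\tilde F$ is analytic in $(\eta,\zeta)$ near $\{\xi\}\times I$. Over a neighborhood of the generic point $\xi$, its singular set lies in finitely many analytic graphs $\zeta=\theta(\eta)$. By Puiseux's theorem with parameters \cite{Paw}, on each side of such a graph $\tilde F$ is a power of $u=|\zeta-\theta(\eta)|^{1/d}$ times an analytic function of $(\eta,u)$. Analyticity in $\zeta$ forces both expansions to be the same power series in $\zeta-\theta(\eta)$. This proves the claim.

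By Lemma \ref{perm}, $(\ell(\xi,\zeta),\tilde F(\xi,\zeta))\in\Gamma_g$ for all $\zeta\in I$. The set $\ell^{-1}(\Sigma_g)$ has dimension less than $n$, so its fiber over $\xi$ is finite. Lemma \ref{sections}(3) now provides $Y$.
\end{proof}

\section{Logarithmic coordinates}

Let $\varphi$ be a germ of a section at $b\in L^n$, over a valued model. Given a tuple $r$ of positive radii, put $rs=(r_1s_1,\ldots,r_ns_n)$. For an analytic germ $h$ at $b$, let $\nm{h}_r$ be the supremum of the norms of the Taylor coefficients of $h(b+rs)$.

\begin{prop}\label{bounded}
We have $\nm{\varphi}_r<\infty$ for some $r$. For every such $r$, the germ $\varphi(b+rs)$ is tame.
\end{prop}
\begin{proof}
Given $r$, put $\ell(\eta,\zeta)=b+\zeta\,r(1,\eta)$, and let $\xi$ and $F$ be as in Lemma \ref{generic}. By Lemma \ref{gauss}(2), $\nm{F_j}$ is the largest norm of a coefficient of degree $j$ of $\varphi(b+rs)$. By Proposition \ref{line}, $F(r_0\zeta)$ is tame for some $r_0>0$, which gives the first assertion.

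If $\nm{\varphi}_r<\infty$, then the $\nm{F_j}$ are bounded, so we can take $\nm{r_0}\geq1$. Hence $F$ itself is tame, say $F=c\,\Phi(p,\zeta/\delta)$. The elements $c,p,\delta$ are values at $\xi$ of $L$-definable functions, and the identity persists near the generic point $\xi$. By Lemma \ref{gauss}(1), we get
$$\varphi\bigl(b+\zeta\,r(1,\xi+\eta)\bigr)=c'\sum_{j,\beta}\Phi'_{j\beta}(p')(\zeta/\delta')^j(\eta/\delta')^\beta,$$
where the right side is tame and $\delta'\leq1$. The coefficient of $\zeta^j$ on the left is a polynomial of degree at most $j$ in $\eta$. So we can delete the terms with $|\beta|>j$. Writing $s=(s_1,s')=\zeta(1,\xi+\eta)$, we obtain
$$\varphi(b+rs)=c'\sum_{|\beta|\leq j}\Phi'_{j\beta}(p')\Bigl(\frac{s_1}{\delta'}\Bigr)^{j-|\beta|}\Bigl(\frac{s'-\xi s_1}{\delta'^2}\Bigr)^{\beta}$$
on an open cone, and therefore near $0$. Thus $\varphi(b+rs)$ is tame over $L\gen{\xi}$.

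For a fixed real series, the existence of such a representation, with $p$ in a fixed small real box, is a first-order statement about the valued model. By (V2), it holds over $L$.
\end{proof}

By Lemmas \ref{tame}(2) and \ref{perm}, $\varphi$ then extends as a section to a box containing $b+r\m^n$.

\begin{prop}\label{log}
After a change of jet coordinates, all the $b_i$ are nonzero and $\nm{\varphi}_r\leq1$ for $r=(|b_1|,\ldots,|b_n|)$.
\end{prop}
\begin{proof}
We show by induction on $m$ that one can achieve $b_1\cdots b_m\neq0$ and $\nm{\varphi}_{r(\rho)}\leq1$ for some $\rho>0$, where
$$r(\rho)=(|b_1|,\ldots,|b_m|,\rho,\ldots,\rho).$$
The case $m=0$ follows from Proposition \ref{bounded}, since $X$ is bounded. Suppose that the assertion holds for some $m<n$. Write $w=(w',w'')$, where $w'$ has $m$ entries, and adjoin the constant $\varphi_0=1$ to the components $\varphi_l$ of $\varphi$. Consider the functions
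\begin{equation}\label{coeff}
w'^{\alpha}\,\partial_{w'}^\alpha\partial_{w''}^\beta\varphi_l\in K(\varphi).
\end{equation}
Let $\nu_j$ be the supremum of the norms of their values at $b$, taken over all $\alpha$, all $l$, and $|\beta|=j$. By Proposition \ref{bounded} and Lemma \ref{tame}(1), it is attained by some function $e_j$ of the form \eqref{coeff}. We have $\nu_0=1$ and $\nm{\varphi}_{r(\rho)}=\sup_j\nu_j\nm{\rho}^j$.

Let $\lambda$ be the largest real number with $\nu_j\lambda^j\leq1$ for all $j$. It is positive, and it is finite because $\varphi$ depends on $w''$. We claim that there are $j_0<j$ with
\begin{equation}\label{tight}
\nu_{j_0}\lambda^{j_0}=\nu_j\lambda^j=\max_{i\geq j_0}\nu_i\lambda^i>0.
\end{equation}
If $\nu_j\lambda^j=1$ for some $j\geq1$, take $j_0=0$. Otherwise $\lambda$ is the radius of convergence of $\sum\nu_jx^j$. In that case, apply Lemma \ref{generic} to
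$$\ell(\eta,\zeta)=\bigl(b'+|b'|\eta',\ b''+\zeta(1,\eta'')\bigr),$$
where $|b'|=(|b_1|,\ldots,|b_m|)$. The tame extension of $\varphi$ is defined at $\ell(\xi,0)$, and $\nm{F_j}=\nu_j$ by Lemma \ref{gauss}(2). So the element $r$ of Proposition \ref{line} has norm $\lambda$, and $\nu_j\lambda^j$ does not tend to $0$. By Lemma \ref{tame}(1), this sequence takes its upper limit infinitely often and eventually does not exceed it. The claim follows.

By \eqref{tight}, $\lambda=\nm{\rho}$ for some $\rho>0$ in $L$. Put $r=r(\rho)$. Again by \eqref{tight}, $\nm{e_{j_0}}_r=\nu_{j_0}=\lambda^{j-j_0}\nu_j$ and $\nm{e_j}_r=\nu_j$. Set $e=e_{j_0}$ if $\lambda\leq1$, and $e=e_j$ otherwise. Then $e(b)\neq0$ and $\nm{e}_r\leq\lambda\nu_j$.

Removing one $w''$-derivative from $e_j$, we get an index $i>m$ and a function $h_0$ of the form \eqref{coeff} with $\partial h_0/\partial w_i=e_j$. Since $j-1\geq j_0$, we have $\nm{h_0}_r\leq\lambda\nu_j$. For all but at most two real numbers $c$, the function $h=h_0+ce\in K(\varphi)$ satisfies
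$$h(b)\neq0,\qquad\nm{h}_r\leq\lambda\nu_j=\nm{\rho\,\partial_ih(b)}.$$
Thus $(h(b+rs)-h(b))/(\rho\,\partial_ih(b))$ is a power series over $V$ in which $s_i$ has coefficient $1$. Substituting it for $s_i$ is an automorphism of $V[[s]]$.

Consequently, replacing $w_i$ by $h$ is a change of jet coordinates. After it, $\varphi$ still has norm at most $1$, provided that the new coordinate is given the radius $|\rho\,\partial_ih(b)|$. Since $\nm{h(b)}\leq\nm{h}_r$, this radius can be replaced by $|h(b)|$. Renumbering the coordinates completes the induction.
\end{proof}

\section{Local uniformization}

Let $(L,V)$ be a valued model and let $k$ be as in (V1). Let $\tau=(\tau_1,\ldots,\tau_d)$ be positive elements of $L$ with multiplicatively independent norms. A \emph{monomial} is an element $c\tau^\lambda$ with $c\in k$ and $\lambda\in\Q^d$.

\begin{lemma}\label{monomial}
The tuple $\tau$ is generic over $k$. Every nonzero element of $k\gen{\tau}$ is a monomial times the value of an invertible real convergent series at a tuple of infinitesimal monomials.
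\end{lemma}
\begin{proof}
We use induction on $d$. For $\theta\in k\gen{\tau_1,\ldots,\tau_{d-1}}$, the induction hypothesis gives $\nm{\theta}\neq\nm{\tau_d}$. Hence $\tau_d\neq\theta$, and $\tau_d-\theta$ has the required form. A monomial bounded by a real number is infinitesimal or lies in $k$. It remains to substitute in Theorem \ref{prep}.
\end{proof}

By a \emph{$k$-series} we mean a germ $c\,\Phi(q,s/\delta)$, where $c,\delta\in k$, $q$ is a tuple of infinitesimals of $k$, and $\Phi$ is a real convergent series. It is $k$-definable and analytic at $0$.

We also need Perron's lemma, cf.\ \cite{Zar}. Given a lattice $\Lambda\subset\Q^d$ of rank $d$ and finitely many $\lambda\in\Q^d$ with $\nm{\tau^\lambda}<1$, there is a basis of $\Lambda$, consisting of vectors with the same property, in which these $\lambda$ have nonnegative coordinates.

\begin{prop}\label{rankone}
Let $\varphi$ be a germ of a section at $b\in L^n$. After a change of jet coordinates, $b\in V^n$, and $\varphi$ agrees near $b$ with a $k$-definable section on a box around the residue $\bar b\in k^n$.
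\end{prop}
\begin{proof}
We apply Proposition \ref{log}, followed by a unimodular monomial change of coordinates with suitable signs. Such a change induces an automorphism of $V[[s]]$. We obtain coordinates $(t,y)$, where $\tau=t(b)$ is as above, the $y_i(b)$ are units of $V$, and $\nm{\varphi}_r\leq1$ for $r=(\tau,1,\ldots,1)$. Let $y_0$ be the tuple over $k$ with $y(b)-y_0\in\m^{n-d}$.

By Proposition \ref{bounded}, $\varphi$ extends to a box containing $b$ and $b_0=(\tau,y_0)$, with the same bound at $b_0$. There are only finitely many germs of sections at $b_0$, and $k\gen{\tau}\prec L$. Hence the germ of $\varphi$ at $b_0$ is $k\gen{\tau}$-definable. If $d=0$, we are done by the identity theorem.

Suppose that $d>0$, and apply Proposition \ref{bounded} over $k\gen{\tau}$. By Lemmas \ref{tame}(1) and \ref{monomial},
$$\varphi(\tau,y)=\Psi(\tau^{\lambda_1},\ldots,\tau^{\lambda_l},y-y_0),$$
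where the components of $\Psi$ are $k$-series and $\nm{\tau^{\lambda_i}}<1$. Put $\tilde\varphi(t,y)=\Psi(t^{\lambda_1},\ldots,t^{\lambda_l},y-y_0)$. Since $\tau$ is generic over $k$, the graph of $\tilde\varphi$ lies in $\Gamma_g$ near $b_0$. For the same reason, the slice $t=\tau$ contains points near $b_0$ outside the closure of $\Sigma_g$. The sections $\varphi$ and $\tilde\varphi$ agree on the slice, and hence near such a point. So they agree on a box containing $b_0$ and $b$.

It remains to eliminate the fractional exponents. By Perron's lemma, $\varphi$ is a $k$-series in $(v,y-y_0)$, where $v_1,\ldots,v_d$ are independent monomials in $t$, with rational exponents and of norm less than $1$ at $b$. Let $\Lambda$ be the lattice generated by $\Z^d$ and by all $\lambda$ for which $t^\lambda$ occurs in a component of this series.

Fix such a $\lambda$. Only finitely many monomials of larger norm occur. Apply to the relevant component a real polynomial in the operators $t_i\partial/\partial t_i$ which kills these monomials but not $t^\lambda$. Then apply a suitable $y$-derivative. We get $h_\lambda\in K(\varphi)$ in which the coefficient of $t^\lambda$ is nonzero at $y_0$, while all the other monomials have smaller norm. By Dickson's lemma, the latter are multiples, by monomials in $v$, of finitely many among them. Hence $h_\lambda/t^\lambda$ is a $k$-series in $y-y_0$ and finitely many monomials of norm less than $1$, and it is nonzero at the origin.

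We do this for finitely many $\lambda$ which, together with $\Z^d$, generate $\Lambda$. By Perron's lemma, some basis of $\Lambda$ gives monomials $u_1,\ldots,u_d$ of norm less than $1$ such that $\varphi$ and the quotients $h_\lambda/t^\lambda$ are $k$-series in $(u^{1/M},y-y_0)$, for some integer $M$. All the exponents that occur lie in $\Lambda$. So these are $k$-series in $(u,y-y_0)$.

Multiplying powers of the $t_i$ and the $h_\lambda$, we obtain $\tilde u_i\in K(\varphi)$ such that $\tilde u_i/u_i$ is $k$-definable, analytic and nonzero at $(u,y)=(0,y_0)$. Then $(\tilde u,y)$ is a system of jet coordinates at $b$, and its value at $b$ has residue $(0,y_0)$. In these coordinates $\varphi$ is $k$-definable and analytic on a box around $(0,y_0)$. It is a section there by Lemma \ref{perm}.
\end{proof}

\begin{theorem}\label{local}
There are finitely many sections $\varphi_i\colon B_i\to X$, defined on open balls in $\R^n$, and closed balls $D_i\subset B_i$, such that the sets $\varphi_i(D_i)$ cover $X$.
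\end{theorem}
\begin{proof}
Let $L$ be finitely generated over $\R_{\mathrm{an}}$, and let $\varphi$ be a germ of a section at $b\in L^n$. We claim that, after a change of jet coordinates, $b$ is infinitesimally close to a real point and $\varphi$ agrees near $b$ with a real section defined around that point.

We use induction on the o-minimal dimension of $L$ over $\R$, the case $L=\R$ being trivial. By (V1), a strictly increasing chain of convex subrings gives a strictly increasing chain of elementary substructures, and so is finite. Hence $L$ has a largest proper convex subring $V$, and $(L,V)$ is a valued model. We may assume that the conclusion of Proposition \ref{rankone} holds.

The field $k$ has smaller dimension than $L$. The induction hypothesis therefore gives a change of jet coordinates $h$ at $\bar b$ and a real section $\varphi'$ with $\varphi=\varphi'\circ h$ on a $k$-definable box around $\bar b$. We may assume that $h$ is analytic, with nonzero Jacobian, on this box. The box contains $b$, and $h(b)-h(\bar b)$ is infinitesimal. This proves the claim.

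Now let $a$ be a point of $X$, in an elementary extension, of dimension $n$ over $\R$. The local inverse of $z$ at $a$ is a section over $\R\gen{a}$. By the claim, $a$ lies in the image of a closed real ball under a real section. By the compactness theorem of logic, finitely many such images cover $X$ up to a set of dimension less than $n$. They are compact and $X$ has pure dimension $n$, so they cover $X$.
\end{proof}

\section{Resolution of singularities}

We glue the charts by means of the desingularization of complex analytic spaces given in \cite{BM2, Wlo}. It is functorial for local isomorphisms, and commutes with complex conjugation.

\begin{notation}\label{charts}
Let $\varphi_i$ be as in Theorem \ref{local}, and let $\varphi_i$ be a section of $g_i$. Let $G\colon X^0\to\PP^1(\R)^q$ list the components of all the $g_i$. Choose a connected complex neighborhood $B_i^\C$ of $B_i$, stable under conjugation, on which $\varphi_i$ is holomorphic and $G\circ\varphi_i$ is meromorphic. Let $Y_i\subset B_i^\C\times\PP^1(\C)^q$ be the graph of $G\circ\varphi_i$.

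On $Y_i$, the point $w\in B_i^\C$ is one of the blocks of $y\in\PP^1(\C)^q$. Hence $(w,y)\mapsto(\varphi_i(w),y)$ embeds $Y_i$ as a locally closed analytic subset of dimension $n$ in
$$P=\C^N\times\PP^1(\C)^q.$$
Let $\tilde Y_i$ be the desingularization of the normalization of $Y_i$, and let $M_i$ be its real locus, which is an $n$-manifold. The projection $\beta_i\colon\tilde Y_i\to B_i^\C$ is a proper modification. Put $\sigma_i=\varphi_i\circ\beta_i\colon M_i\to X$ and $C_i=M_i\cap\beta_i^{-1}(D_i)$. The sets $C_i$ are compact, and their images cover $X$.

Let $M_i^1$ be the set of $p\in M_i$ such that $\beta_i$ is an isomorphism over a neighborhood of $\beta_i(p)$, $\sigma_i$ is an immersion at $p$, $\sigma_i(p)\in X^0$, and $G$ is analytic near $\sigma_i(p)$. Its complement is closed, subanalytic and nowhere dense. On $M_i^1$ we have $g_i\circ\sigma_i=\beta_i$, so $\sigma_i$ embeds $M_i^1$ as an open subset of $X^0$. Finally, put
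$$Z=\bigcup_i\sigma_i(C_i\setminus M_i^1).$$
This is a compact subanalytic set with $\dim Z<n$.
\end{notation}

For $p\in M_i$ and $p'\in M_j$, we write $p\sim p'$ if there is an analytic isomorphism of germs $(M_i,p)\to(M_j,p')$ commuting with the maps to $X$.

\begin{lemma}\label{glue}
Let $p_m\in M_i^1$ and $p_m'\in M_j^1$ converge to $p\in M_i$ and $p'\in M_j$. If $\sigma_i(p_m)=\sigma_j(p_m')$ for all $m$, then $p\sim p'$.
\end{lemma}
\begin{proof}
The points $p_m$ and $p'_m$ have the same image in $P$. Near that image, both $Y_i$ and $Y_j$ coincide with the complexified graph of $G$. The images of $p$ and $p'$ in the normalizations determine irreducible branches of $Y_i$ and $Y_j$ at one point of $P$. These branches share $n$-dimensional pieces arbitrarily close to that point, so they are equal.

The corresponding germs of the normalizations are therefore isomorphic over $P$, compatibly with conjugation. By functoriality, the isomorphism lifts to the parts of $\tilde Y_i$ and $\tilde Y_j$ lying over these germs. For large $m$ the lift sends $p_m$ to $p_m'$, because $p_m'$ is the only point of $\tilde Y_j$ over its image in $P$. Hence it sends $p$ to $p'$.
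\end{proof}

\begin{theorem}\label{main}
For a compact subanalytic set $X\subset\R^N$ of pure dimension $n$, the following conditions are equivalent:
\begin{enumerate}[label=\upshape(\alph*)]
\item $X$ has a resolution.
\item $X$ is generically arc-symmetric.
\item $X$ has the continuation property.
\end{enumerate}
\end{theorem}
\begin{proof}
In view of Proposition \ref{easy}, it remains to prove that (c) implies (a). We use Notation \ref{charts}. Let $X'$ be the quotient of $\coprod M_i$ by $\sim$, and let $\sigma\colon X'\to X$ be the induced surjection.

The relation $\sim$ is open. It identifies no two points of the same $M_i$, since $\sigma_i$ is injective on a dense open set. Its graph is closed by Lemma \ref{glue}, because a pair of equivalent points can be moved slightly into $M_i^1\times M_j^1$. Thus $X'$ is a Hausdorff analytic manifold covered by the open sets $M_i$, and $\sigma$ is analytic.

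The set $\sigma^{-1}(Z)$ is nowhere dense. So any $p\in M_i$ is a limit of points $p_m\in M_i^1$ with $\sigma_i(p_m)\notin Z$. After passing to a subsequence, $\sigma_i(p_m)=\sigma_j(p'_m)$ for a fixed $j$ and a convergent sequence $p'_m\in C_j\cap M_j^1$. By Lemma \ref{glue}, $p$ is equivalent to a point of $C_j$. Hence the sets $C_j$ cover $X'$, which is therefore compact.

Consequently, each point of $X'$ over $x\in X\setminus Z$ is represented in some $C_j\cap M_j^1$. At such a point $\sigma_j$ is a local isomorphism onto $X$, so any two of them are equivalent. Thus $\sigma$ is an isomorphism over $X\setminus Z$, as required.
\end{proof}

\begin{cor}\label{arcsym}
Let $Y\subset\R^N$ be a compact arc-symmetric subanalytic set of dimension $n$. Then the closure $X$ of its $n$-dimensional regular part has a resolution.
\end{cor}
\begin{proof}
Let $\psi$ be as in the continuation property. Arc-symmetry gives $\psi(W)\subset Y$. The open set $\psi^{-1}(Y\setminus X)$ is mapped into a set of dimension less than $n$, and so is empty. Hence Theorem \ref{main} applies.
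\end{proof}

\section{Arc-analytic functions}

Let $M$ be a compact analytic manifold of dimension $n$, embedded in a Euclidean space. A function on $M$ is \emph{arc-analytic} if it is analytic along every analytic arc. A \emph{complete family} is a finite family of maps $\pi\colon W\to M$, each a composite of finitely many local blowings-up with smooth centers, together with compact subsets of their sources whose images cover $M$.

By \cite[Theorem 1.4]{BM} or \cite{Par}, a function $f$ is arc-analytic and subanalytic if and only if all the $f\circ\pi$ are analytic for some complete family. Such a function is continuous. We say that $\sigma\colon M'\to M$ is \emph{dominated by local blowings-up} if all the members of some complete family factor analytically through $\sigma$.

\begin{theorem}\label{functions}
For a function $f\colon M\to\R$, the following conditions are equivalent:
\begin{enumerate}[label=\upshape(\alph*)]
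\item $f$ is arc-analytic and subanalytic.
\item There is a resolution $\sigma\colon M'\to M$, dominated by local blowings-up, such that $f\circ\sigma$ is analytic.
\end{enumerate}
\end{theorem}
\begin{proof}
The result just recalled shows that (b) implies (a). Suppose that (a) holds. The graph $X$ of $f$ is compact, subanalytic, arc-symmetric and of pure dimension $n$. Let $M'\to X$ be the resolution constructed in Theorem \ref{main}, and let $\sigma$ be its composite with the projection onto $M$. Then $f\circ\sigma$ is analytic. The map $\sigma$ is a resolution of $M$, since $f$ is analytic outside a closed subanalytic set of dimension less than $n$.

Choose a complete family making $f$ analytic. For a member $\pi\colon W\to M$, the map $\psi=(\pi,f\circ\pi)\colon W\to X$ has generic rank $n$, so $G\circ\psi$ is meromorphic. Refining the family by principalization of ideals, we may assume that $G\circ\psi$ is an analytic map into $\PP^1(\R)^q$.

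Let $w\in W$. For some $j$, this point is a limit of points whose images lie in $\sigma_j(C_j\cap M_j^1)$. Near those points $\psi=\varphi_j\circ g_j\circ\psi$. Hence $(g_j\circ\psi)(w)\in D_j$, and the same identity holds near $w$.

By Hironaka's Chow lemma \cite{Hir}, near $(g_j\circ\psi)(w)$ the modification $\beta_j$ is dominated by the blowing-up of a nonzero coherent ideal. Multiplying this ideal by its conjugate, we may take it to be real. After its pullback to a neighborhood of $w$ is principalized by blowings-up, $g_j\circ\psi$ lifts to $M_j\subset M'$. By compactness, finitely many such neighborhoods give a complete family that factors through $\sigma$.
\end{proof}

\begin{remark}
The results also hold over bounded parts of noncompact sets, and in particular for germs. If $Y\subset\R^N$ is closed, subanalytic and arc-symmetric, then
$$\{(x,y)\in Y\times\R:y^2=R^2-|x|^2\}$$
is compact and arc-symmetric, and its part $y>0$ is a copy of $Y\cap\{|x|<R\}$. Corollary \ref{arcsym} thus gives a proper resolution of the top-dimensional part of the latter set. If $Y$ is a manifold and $R^2$ is a regular value of $|x|^2$ on $Y$, then the double is a manifold, and Theorem \ref{functions} applies in the same way.
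\end{remark}

\end{document}
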